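# The Weisfeiler–Leman closure in truly subcubic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stable colouring of the classical (two-dimensional) Weisfeiler–Leman algorithm, also called the coherent closure, has been computable in time $O(n^3\log n)$ since 1990. We give a randomized algorithm with running time $O(n^{(3+\omega)/2+\varepsilon})$, where $\omega$ is the exponent of matrix multiplication. With $\omega\le 9/4$ this is $O(n^{2.626})$. The same bound covers an entire online sequence of refinements.

## 1. Introduction

The classical Weisfeiler–Leman (WL) algorithm [18] starts with a colouring $\chi$ of the ordered pairs of an $n$-element set, for example by "loop", "edge" and "non-edge". An *iteration* splits each colour according to the multiset of all $(\chi(x,z),\chi(z,y))$ seen by its pairs $(x,y)$. The partition at which this process stops is the *coherent closure*. It is a basic object in isomorphism testing, algebraic combinatorics and finite model theory.

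For the one-dimensional version, colour refinement, Berkholz, Bonsma and Grohe [1] asked whether Hopcroft's smaller-half technique [9] can be beaten. They proved that no partition-refinement algorithm beats it. The same technique gives the best known bound in dimension two. We show that in dimension two it can be beaten by a polynomial factor.

**Previous results.**

- Immerman and Lander [10] compute the coherent closure in time $O(n^3\log n)$. To our knowledge this has not been improved, even with randomization. It is still the bound quoted in 2026 [14].
- Skresanov [17] uses random substitution and fast matrix multiplication. He computes the closure in time $O(n^{1+\omega}\log^2 n)$ and tests coherence in time $O(n^\omega\log n)$.
- The number of iterations can be $\Omega(n)$ (Fürer [7]). It is $O(n\log n)$ by Lichter, Ponomarenko and Schweitzer [13], and at most $5(n-1)$ by Döring and Neuen [3]. Thus even quadratic time per iteration would only give a cubic algorithm.

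**Theorem 1.** *Fix $\varepsilon,\kappa>0$. A randomized word-RAM algorithm computes the coherent closure of any colouring of the pairs of an $n$-element set in time*
$$O\big(n^{(3+\omega)/2+\varepsilon}\big),$$
*with error probability at most $n^{-\kappa}$.*

*The algorithm also works online. A request is a list $L$ of pairs, which may depend on the partitions computed so far. It is answered by passing to the coarsest coherent refinement in which $L$ is a union of colours. Any sequence of requests is served within the above total time, plus $\tilde O(|L|+1)$ per request.*

Here $\tilde O$ hides powers of $\log n$. The exponent is $2.625+\varepsilon$ with $\omega\le9/4$ [15, 16], and is below $2.686$ with $\omega<2.3712$ [4]. Strassen's algorithm already makes it less than 3.

Apply the theorem to the disjoint union of two graphs. This decides, in the same time, whether they satisfy the same sentences of three-variable counting logic [2]. Equivalently, it decides whether they have equal homomorphism counts from all graphs of treewidth at most two [5]. The online statement covers a whole branch of an individualisation-refinement search, as [1] does in dimension one.

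The proof has two by-products.

**Proposition 2.** *Coherence of a colouring can be tested in randomized time $\tilde O(n^2)$.*

**Corollary 3.** *If WL never distinguishes two vertices of a graph, for example if the graph is vertex-transitive, then it stabilizes after $O(\sqrt n\log n)$ iterations.*

Our algorithm is Monte Carlo, and it outputs the partition rather than canonical colour names. We make no claim about dimensions other than two.

**Method.** An iteration is a matrix product followed by a split. We avoid most of these products using three ideas.

1. Closure under products means that averaging over colours commutes with multiplication (Lemma 5). A fingerprint of this identity can be maintained dynamically, and it shows where work is needed.
2. We compute only the exceptional entries of a product, by sparse recovery. Subtracting the regular part can cost the area of a whole block. An uncertainty principle (Lemma 7) shows that we pay this only $\tilde O(\sqrt n)$ times per block.
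3. Some of the remaining products are matrix–vector products that arrive one at a time. A dimension argument (Lemma 14) shows that almost all of them can use a sparse matrix.

We borrow fingerprinting from Freivalds [6], the use of sparse recovery in matrix multiplication from [11], and chains of semisimple algebras from [13]. A distinction between big and small vertex classes was used for the iteration number in [12].

## 2. Colourings

Let $\Omega=\{1,\dots,n\}$, with $n$ sufficiently large. A *colouring* is a partition of $\Omega^2$ into *colours*. We identify a set of pairs with its 0/1 matrix and write $W$ for the real span of the colours. To *restrict* a matrix to a set is to zero its other entries. A product of subspaces means the span of the products. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_F$ for the Frobenius inner product and norm, and $\|\cdot\|$ for the operator norm.

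A colouring is *normal* if the following hold.

- **(N1)** The diagonal is a union of colours. The corresponding subsets of $\Omega$ are the *fibres*.
- **(N2)** The transpose of a colour is a colour.
- **(N3)** Each colour $c$ lies in a *block* $X\times Y$, for fibres $X$ (its *source*) and $Y$ (its *target*). Every row $x\in X$ contains the same number $\operatorname{val}(c)$ of pairs of $c$.

By transposition, all columns $y\in Y$ also contain equally many pairs of $c$. A normal colouring is *coherent* if $WW\subseteq W$. The coherent closure of a colouring is its coarsest coherent refinement.

For unions of fibres $U,U'$, let $W_{UU'}$ consist of the matrices in $W$ supported on $U\times U'$. A triple of fibres $(X,Z,Y)$ is *closed* if $W_{XZ}W_{ZY}\subseteq W$. This is equivalent to $(Y,Z,X)$ being closed.

**Fact 4** ([13]). *A strictly increasing chain of nonzero semisimple subalgebras of $\mathbb C^{m\times m}$ has at most $2m$ members.*

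An algebra generated by a transposition-closed set of real matrices is semisimple, so Fact 4 applies to such algebras.

Let $\mathbb E$ be the orthogonal projection onto $W$. It averages a matrix over each colour. Part (a) below is the familiar module property of conditional expectations.

**Lemma 5.** *In a normal colouring, let $X$ be a fibre, let $g$ be a colour in the block $Z\times Y$, and let $z\in Z$.*

*(a) If $(X,Z,Y)$ and $(X,Y,Z)$ are closed, then $\mathbb E(M)g=\mathbb E(Mg)$ for every $M$ supported on $X\times Z$.*

*(b) If $\mathbb E(e_xe_z^T)g=\mathbb E(e_xe_z^Tg)$ for all $x\in X$, even just modulo a prime $p>n^2$, then $W_{XZ}\,g\subseteq W$.*

*Proof.* (a) For $w\in W_{XY}$ we have $\langle (M-\mathbb EM)g,w\rangle=\langle M-\mathbb EM,wg^T\rangle=0$. Hence $\mathbb E(Mg)=\mathbb E(\mathbb E(M)g)=\mathbb E(M)g$.

(b) Each colour $c\subseteq X\times Z$ contains some pair $(x,z)$, and then $\mathbb E(e_xe_z^T)=c/|c|$. So $cg$ is constant on colours modulo $p$. Its entries lie in $\{0,\dots,n\}$, so $cg\in W$. ∎

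*Proof of Proposition 2.* Check normality directly. Over a prime field of sufficiently large polynomial size, choose random vectors $u,u',v,v'$ and a random linear combination $b$ of the colours. Evaluate
$$u'^T\big(\mathbb E(uv'^T)\,b-\mathbb E(uv'^Tb)\big)v$$
with $O(n^2)$ operations. This is a polynomial of degree five in the random choices. By Lemma 5 it is identically zero exactly when the colouring is coherent. Apply the Schwartz–Zippel lemma. ∎

## 3. An uncertainty principle

Splitting off a colour of density $\delta$ makes progress $\delta$ in Hopcroft's sense. We show that it also makes progress $1/\delta$ in a log-determinant potential.

**Lemma 6.** *Let $J$ be an orthogonal projection, let $K\succeq J$, and let $N$ be symmetric with $\|N\|\le1$. Then*
$$\log\det(I+K+NKN)-\log\det(I+K)\ \ge\ \tfrac18\|JNJ\|_F^2 .$$

*Proof.* The left side equals $\log\det(I+G^TG)$, where $G=K^{1/2}N(I+K)^{-1/2}$. Put $R=(K(I+K)^{-1})^{1/2}$. The eigenvalues $\lambda_j$ of $G$ are those of $R^{1/2}NR^{1/2}$, so they lie in $[-1,1]$.

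Weyl's inequality [19] gives $\det(I+G^TG)\ge\prod_j(1+\lambda_j^2)$. To see this, triangularize $G$ unitarily, expand the determinant as the sum of the squared moduli of all square minors, and keep the principal minors. So the left side is at least $\frac12\sum_j\lambda_j^2=\frac12\operatorname{tr}(RNRN)$.

Finally, $R\succeq R^2=I-(I+K)^{-1}\succeq I-(I+J)^{-1}=J/2$. Using this for each factor $R$ gives $\operatorname{tr}(RNRN)\ge\frac14\operatorname{tr}(JNJN)$. ∎

**Lemma 7.** *For $i=1,\dots,m$, let $W_i^0\subseteq W_i^1\subseteq W_i^2\subseteq W_i^3$ be spans of normal colourings, with $W_i^3\subseteq W_{i+1}^0$. Let $X_i,Y_i$ be fibres of all four, with $X_i\supseteq X_{i+1}$ and $Y_i\supseteq Y_{i+1}$. Suppose that*

*(i) for $j=0,2$, the restriction of $W_i^jW_i^j$ to $(X_i\cup Y_i)^2$ lies in $W_i^{j+1}$;*

*(ii) some colour of $W_i^1$ in $X_i\times Y_i$ is split in $W_i^2$.*

*Then $m=O(\sqrt n\log^2n)$. If $|X_m|\ge\frac34|X_1|$ and $|Y_m|\ge\frac34|Y_1|$, then $m=O(\sqrt n\log n)$.*

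*Proof.* The sequence can be cut into $O(\log n)$ pieces that satisfy the size condition, so we assume that condition.

By (ii), choose a colour $c_i\subseteq X_i\times Y_i$ of $W_i^1$ and a colour $h_i\subset c_i$ of $W_i^2$ with $|h_i|\le|c_i|/2$. Put $\delta_i=|h_i|/(|X_i||Y_i|)$. A pair belongs to at most $2\log_2n$ of the sets $h_i$, so
$$\sum_i\delta_i=O(\log n).\tag{1}$$

Define
$$N_i=\frac{\sqrt{|X_i||Y_i|}}{2|h_i|}\Big(h_i-\frac{|h_i|}{|c_i|}\,c_i\Big).$$
Then $N_i\in W_i^2$ and $N_i\perp W_i^1$. Both terms in the bracket are nonnegative, with constant row sums and constant column sums on the block. So each has operator norm $|h_i|/\sqrt{|X_i||Y_i|}$, and $\|N_i\|\le1$.

By regularity, at least half of $h_i$ lies in $X_m\times Y_m$. The bracket is at least $1/2$ on $h_i$. Let $U=X_m\cup Y_m$, and let $J$ be the coordinate projection onto $U$. We obtain
$$\|JN_iJ\|_F^2\ge\frac1{32\,\delta_i}.\tag{2}$$

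For $x\in U$, let $V_x^j$ be the space of $x$-th rows of matrices in $W_i^j$, and let $\Pi_x^j$ be the orthogonal projection onto it. We claim that, for $N\in\{N_i,N_i^T\}$,
$$\Pi_x^3\ \succeq\ \Pi_x^0+N^T\Pi_x^0N.\tag{3}$$

Let $F\in\{X_i,Y_i\}$ contain $x$, and let $w,w'\in W_i^0$ be supported on the rows $F$. By (i), $wN\in W_i^3$. Hence $V_x^0N\subseteq V_x^3$.

The inner product of the $x$-th rows of $wN$ and $w'$ is a row sum of their entrywise product, which lies in $W_i^3$. By (N3), it is the same for all rows in $F$. Its sum over these rows is $\langle wN,w'\rangle=\langle N,w^Tw'\rangle$. This is zero, by (i) and $N\perp W_i^1$. Hence $V_x^0N\perp V_x^0$.

Thus $N^T\Pi_x^0N$ is a positive semidefinite contraction whose range lies in the orthogonal complement of $V_x^0$ in $V_x^3$. This proves (3).

For each colouring in the sequence, put $K=\sum_{x\in U}\Pi_x$ and $\Phi=\log\det(I+K)$. By (N1) we have $J\preceq K\preceq nI$. So $0\le\Phi\le n\log(n+1)$, and $\Phi$ never decreases under refinement. Sum (3) over $x\in U$ and apply Lemma 6 to
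$$K\oplus K,\qquad J\oplus J,\qquad \begin{pmatrix}0&N_i\\N_i^T&0\end{pmatrix}.$$
Together with (2), this shows that $\Phi$ grows by at least $1/(256\,\delta_i)$ from $W_i^0$ to $W_i^3$. Hence $\sum_i1/\delta_i=O(n\log n)$. By (1) and Cauchy–Schwarz, $m^2=O(n\log^2n)$. ∎

*Proof of Corollary 3.* Every colour of every iterate is a union of colours of the closure. So every iterate is normal, with the single fibre $\Omega$. Group the iterations in threes and apply Lemma 7. ∎

## 4. Bookkeeping

Fix $\tau>\omega$ and put $\sigma=\lceil\sqrt n\rceil$. We prove the time bound $\tilde O(\sigma^{3+\tau})$. Since $\tau>2$, terms of size $\tilde O(n^2\sigma)$ are within this bound.

### 4.1 Splitting and normalizing

We start from the coherent colouring with two colours, the diagonal and its complement, and split it according to the input. Sets and sparse vectors are stored in balanced search trees.

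Colours have *names* in $\{1,\dots,n^2\}$. When a colour is split, a largest part keeps the name. The other parts get fresh names, and their pairs *move*. A pair moves at most $2\log_2n$ times. A split is specified by listing all parts but one, and costs $\tilde O(1)$ per listed or moved pair.

After every step of the algorithm we *normalize*, that is, pass to the coarsest normal refinement.

**Lemma 8.** *All normalizations together take time $\tilde O(n^2)$.*

*Proof.* We run colour refinement, as in [1], on a digraph with vertex set $\Omega^2$ and three kinds of arcs:
$$(x,y)\to(y,x),\qquad(x,y)\to(x,x),\qquad(x,x)\to(x,y).$$
Given (N1), a colouring is normal exactly when pairs of the same colour have equally many arcs of each kind into each colour.

Process each fresh name once: split all colours by the numbers of arcs into the set currently bearing that name. These splits are forced. The set processed for a name is the union of the present colour of that name and colours with younger names. So when no name is pending, the processed sets and the two initial colours span $W$, and the colouring is normal.

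Each of the $3n^2$ arcs is examined at most once per move of its head. ∎

### 4.2 Big, small and light

A fibre bears the name of its diagonal colour. It is *big* if it has at least $\sigma$ vertices, and *small* otherwise. Let $S$ be the union of the small fibres; this set only grows. A colour is *light* if $\operatorname{val}(c)\le\sigma$. Every colour with a small target is light.

At most $\sigma$ names ever belong to big fibres. Indeed, the last big set bearing a name has no big descendant, so these last sets are disjoint. Each vertex bears $O(\log n)$ fibre names, so the initial sizes of all fibre names sum to $\tilde O(n)$.

We partition $S$ into *panels*. When small fibres arise from a big one, we add them one at a time to the current panel. We start a new panel once the current one has at least $\sigma$ vertices. There are at most $\sigma+1$ panels. Each is a union of fibres and has fewer than $2\sigma$ vertices.

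The *record* of a pair $(x,y)$ consists of the name of its colour, the names of the fibres of $x$ and $y$, and flags saying whether the colour is light and the fibres are small. Each record changes $O(\log n)$ times. After each normalization we update our data structures by going through the changed records.

### 4.3 Randomness

Let $p$ be a prime of sufficiently large polynomial size. Two $\sigma\times\sigma$ matrices over $\mathbb F_p$ can be multiplied in time $\tilde O(\sigma^\tau)$, by reducing a fixed rational bilinear algorithm modulo $p$. Rectangular products are cut into such tiles.

Take indeterminates $\alpha_c,\beta_c$ for each colour name, and vectors of indeterminates $u,u',v$ indexed by $\Omega$. Put
$$a=\sum_c\alpha_c\,c,\qquad b=\sum_c\beta_c\,c,\qquad a_\Gamma=\sum_{c\in\Gamma}\alpha_c\,c$$
for a set $\Gamma$ of colours. Two entries of $a_\Gamma b$ are equal as polynomials over $\mathbb F_p$ exactly when the corresponding entries of $cg$ are equal for all $c\in\Gamma$ and all colours $g$. We write $v_Y$ for the restriction of $v$ to $Y$.

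We describe an *ideal algorithm* that compares polynomials exactly. Its only random choices are the samples in the procedure Multiply below. Ties and fresh names are decided by fixed rules that depend only on the sets and names involved.

The real algorithm uses three further, independent sources of randomness.

- It substitutes random field elements for the indeterminates, once and for all.
- It uses the sketches of Lemma 9.
- It fixes a random order of $\Omega$. The *representative* of a big fibre is its first vertex in this order. The representative of a small fibre is its numerically least vertex.

No decision of the ideal algorithm depends on these three sources. It makes polynomially many comparisons of bounded-degree polynomials and decodes polynomially many vectors. By a union bound over this ideal run, the real algorithm follows it with high probability. Throughout, this means with failure probability $n^{-C}$ for any desired constant $C$.

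In the ideal run, the sets bearing a given fibre name form a decreasing sequence that is independent of the random order. While the name is big, its number of representatives is at most the number of left-to-right minima of a random permutation. With high probability this is $O(\log n)$. So big fibres have $\tilde O(\sigma)$ representatives in total.

The next lemma is standard; compare [8].

**Lemma 9.** *For each $d$ there is a random matrix $H_d$ over $\mathbb F_p$ with $n$ rows, $\tilde O(d)$ columns and $\tilde O(1)$ nonzero entries per row, with the following property. For any fixed row vector $w$, given $wH_d$, one can with high probability in time $\tilde O(d)$ recover $w$ if it has at most $d$ nonzero entries, and otherwise report that it has more.*

*Proof.* Choose random $\rho_y\in\mathbb F_p$. Hash $\Omega$ into $2d$ buckets, independently $O(\log n)$ times. For each bucket, store $\sum w_y$, $\sum yw_y$ and $\sum\rho_yw_y$. A bucket proposes the entry $w_y=\lambda\ne0$ if its three sums agree with those of $\lambda e_y$.

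The first two sums determine the candidate, so a false proposal has probability at most $1/p$. If $w$ has at most $d$ nonzero entries, then with high probability each is alone in some bucket. The total $\sum_y\rho_yw_y$ tests whether the proposals account for all of $w$. ∎

### 4.4 Stored sums

We maintain the following for all colours $c$, fibres $Y$ and powers of two $d\le2n$. Here $b_Y$ is the restriction of $b$ to $\Omega\times Y$.
$$|c|,\quad u^Tc,\quad u'^Tc,\quad u^Tcv,\quad u'^Tcv,\quad bv_Y,\quad cH_d,\quad b_YH_d .$$
We also keep a list of the colours in each block. Each pair contributes to $\tilde O(1)$ stored numbers, in a way determined by its record. So the total maintenance time is $\tilde O(n^2)$.

## 5. The algorithm

### 5.1 Computing the exceptional entries of a product

The procedure **Multiply**$(X,\Gamma,\mathcal Y)$ takes a big fibre $X$, a nonempty set $\Gamma$ of colours with source $X$, and a set $\mathcal Y$ of at most $\sigma$ fibres. Let $M=a_\Gamma b$.

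**(M1)** For every colour $h$ in a block $X\times Y$ with $Y\in\mathcal Y$, compute $M$ at $\Theta(\log n)$ random pairs of $h$. Let $f(h)$ be a most frequent value in this sample. A pair of $h$ at which $M\neq f(h)$ is a *defect*. A block is *touched* if it contains a defect.

**(M2)** For each touched block $X\times Y$, find the least $d_Y\in\{1,2,4,\dots\}$ such that at least half of its rows contain at most $d_Y$ defects. Find the defects in these rows, with their values. The other rows are *abandoned* in this block.

**(M3)** Split each colour of each touched block. Its pairs in abandoned rows form one part. Its other pairs are grouped by the value of $M$.

The rows abandoned in a block form at most half of $X$. After normalization they are a union of fibres.

Let $s$ be the number of pairs in the colours of $\Gamma$. Let $q_Y$ and $D_Y$ be the numbers of colours and defects in $X\times Y$. Let $q$ and $D$ be their sums over $\mathcal Y$.

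**Lemma 10.**

*(a) With high probability, all calls together have $\tilde O(n^2)$ defects, and all executions of (M3) take time $\tilde O(n^2)$.*

*(b) For each touched block, either $D_Y\ge|X|d_Y/4$, or $d_Y=1$ and the next normalization splits $X$.*

*(c) With sums over the touched blocks, (M1) and (M2) take time*
$$\tilde O\Big(s\big(|\mathcal Y|+q/|X|\big)+s\min\{\sigma,\textstyle\sum_Y d_Y\}+\sigma^{\tau-1}D+\sum_Y|X|\min\{|Y|,\,q_Yd_Y\}\Big).$$

We call the last sum the *subtraction cost*.

*Proof.* (a) With high probability, a value taken on more than two thirds of $h$ is chosen as $f(h)$. Then every defect, and every pair in an abandoned row, ends up in a part of size at most $\frac23|h|$. This can happen to a pair only $O(\log n)$ times. These are the only pairs that (M3) must list.

(b) If $d_Y\ge2$, then more than half of the rows contain more than $d_Y/2$ defects. If $d_Y=1$ and $D_Y<|X|/4$, then some row has no defect. A part containing a defect misses that row, so (N3) forces $X$ to split.

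(c) Each row of $a_\Gamma$ in $X$ has $s/|X|$ nonzero entries. So the samples cost $\tilde O(qs/|X|)$. The block $X\times Y$ is touched exactly when
$$(u^Ta_\Gamma)(bv_Y)\ne\sum_{h\subseteq X\times Y}f(h)\,u^Thv .$$
These tests cost $\tilde O(s|\mathcal Y|+q)$. Since $s\ge|X|$, this is within the bound.

For (M2) we use stages $d=1,2,4,\dots$. Suppose that $k$ touched blocks are unfinished at stage $d$. For each of them we compute
$$a_\Gamma(b_YH_d)-\sum_{h\subseteq X\times Y}f(h)\,hH_d$$
and decode each row by Lemma 9. A row of $hH_d$ has $\tilde O(\min\{\operatorname{val}(h),d\})$ nonzero entries. So the subtracted term and the decoding are covered by the subtraction cost.

The $k$ first terms form a single product of $a_\Gamma$ with a matrix of $\tilde O(kd)$ columns. If $kd\le2\sigma$, we compute it directly in time $\tilde O(skd)$. Otherwise we use fast multiplication, in time
$$\tilde O\Big(\frac{|X|}\sigma\cdot\frac n\sigma\cdot\frac{kd}\sigma\cdot\sigma^\tau\Big)=\tilde O\big(|X|kd\,\sigma^{\tau-1}\big).$$
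In this case $d\ge2$, because $k\le\sigma$. So $|X|kd\le4D$ by (b). ∎

### 5.2 Rounds

*Rounds* handle the blocks whose two fibres are both big. Call a colour *new* if it or its transpose bears a name created since the start of the previous round. Let $A^-$ be the set of rows abandoned in some block in the previous round. Before the first round, we use the initial two-colour colouring as the reference and put $A^-=\emptyset$.

For a big fibre $X$, define $\Gamma_X$ as follows. If $X\subseteq A^-$, it consists of all colours with source $X$. Otherwise it consists of the new colours with source $X$.

A round is *due* if some $\Gamma_X$ is nonempty. The round calls Multiply$(X,\Gamma_X,\{\text{big fibres}\})$ for each such $X$. All calls use the colouring at the start of the round, and their splits are applied at its end. The calls concern disjoint blocks.

**Lemma 11.** *Let $W$ be the span at the start of a round, and let $B$ be the union of the big fibres at that time. Let $A$ be the set of rows abandoned in the round, and let $W^+$ be the span after the round and its normalization. Then the restriction of $WW$ to $(B\setminus A)^2$ lies in $W^+$.*

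*If no round is due, every triple with two big ends is closed.*

*Proof.* Use induction on the rounds. Let $X,Y$ be big. For $c\in\Gamma_X$, the restriction of $cW$ to $(X\setminus A)\times(Y\setminus A)$ lies in $W^+$ by construction. By transposition, so does the restriction of $Wc^T$ for $c\in\Gamma_Y$. This suffices if $X$ or $Y$ lies in $A^-$.

Otherwise both are disjoint from $A^-$. Let $W^-$ be the span at the start of the previous round. Each old name is borne by exactly one current colour, so $W$ is spanned by $W^-$ and the new colours. Products with a new factor have just been treated. The restriction of $W^-W^-$ to $X\times Y$ lies in $W$, by induction or by coherence of the initial colouring.

The last assertion is the same argument with all $\Gamma_X$ empty. ∎

### 5.3 The main loop

Let $P$ be a panel and let $g$ be a colour in a block $Z\times Y$ with $Y$ small. Let $z$ be the representative of $Z$. Define the polynomial
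$$\theta(P,g)=|Z|\cdot u'^T\big(\mathbb E(u_Pe_z^T)\,g-\mathbb E(u_Pe_z^Tg)\big)v .$$
Lemma 5 gives two facts.

- **(T1)** If $W_{PZ}\,g\not\subseteq W$, then $\theta(P,g)\ne0$.
- **(T2)** If $\theta(P,g)\neq0$, then $(X,Z,Y)$ or $(X,Y,Z)$ is not closed for some fibre $X\subseteq P$. If all triples $(X,Y,Z)$ with $X\subseteq P$ are closed, then $W_{PZ}\,g\not\subseteq W$.

For the last assertion, note that the proof of Lemma 5(a) uses closure of $(X,Z,Y)$ only to get $\mathbb E(M)g\in W$.

After splitting according to the input or a request, we normalize. We then repeatedly perform the **first applicable** step below and normalize again, until no step applies.

1. If a round is due, perform it.
2. If $cW_{\Omega Y}\not\subseteq W$ for a light colour $c$ with big source $X$ and a small fibre $Y$, call Multiply$(X,\{c\},\{Y\})$.
3. If $\theta(P,g)\ne0$ for some $g\subseteq Z\times Y$ with $Z$ and $Y$ small, let $U$ be the union of $P$ and the panels containing $Z$ and $Y$. Perform $1+\lceil2\log_2n\rceil$ WL iterations inside $U^2$. Each splits the colours in $U^2$ by the entries of $a[U,U]\,b[U,U]$.
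4. If $W_{PZ}\,g\not\subseteq W$ for a panel $P$ and some $g\subseteq Z\times Y$ with $Z$ big and $Y$ small, split the colours in $P\times Y$ by the entries of $ab$.
5. If $W_{X\Omega}W_{\Omega Y}\not\subseteq W$ for a big $X$ and a small $Y$, split the colours in $X\times Y$ by the entries of $ab$.

Among several candidates we take the lexicographically first $(X,c,Y)$, $(g,P)$ or $(X,Y)$, ordered by names and panel numbers. Section 7 shows how to find it.

**Correctness.** Suppose that no step applies. Triples with two big ends are closed by Lemma 11. Triples with two small ends are closed by (T1) and Steps 3 and 4. All other triples are closed by Step 5. So the colouring is coherent.

Let $\mathcal C$ be the desired closure. We claim that $\mathcal C$ always refines the current colouring. Normalization preserves this, because $\mathcal C$ is normal. Every product we use is constant on the colours of $\mathcal C$. In Multiply, the defects therefore form a union of colours of $\mathcal C$, and so the abandoned rows form a union of fibres of $\mathcal C$. Hence every split preserves the claim, and the final colouring is $\mathcal C$.

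## 6. The number and cost of the steps

**Lemma 12.** *Steps 1 and 2 are performed $\tilde O(\sigma^3)$ times and take total time $\tilde O(\sigma^{3+\tau})$.*

*Proof.* **Step 2.** Here $s\le\sigma|X|$ and $q\le|Y|<\sigma\le|X|$, and the block is touched. So the call costs $\tilde O(\sigma|X|d_Y)$.

In the first case of Lemma 10(b), this is $\tilde O(\sigma)$ per defect, and there are at least $\sigma/4$ defects. The second case occurs at most $n$ times and costs $\tilde O(\sigma n)$ each time. So there are $\tilde O(\sigma^3)$ calls, of total cost $\tilde O(n^2\sigma)$.

**Step 1, apart from subtraction.** The sum of $s$ over all calls is $\tilde O(n^2)$, for two reasons. If a pair lies in a new colour, then it or its transpose has moved since the start of the previous round. If $X\subseteq A^-$, then $X$ is at most half of the fibre that contained it at that time.

Every call has $s\ge\sigma$, so there are $\tilde O(\sigma^3)$ rounds. Also $q\le n\le\sigma|X|$. So a call costs $\tilde O(\sigma s+\sigma^{\tau-1}D)$ apart from subtraction. These costs sum to $\tilde O(n^2\sigma^{\tau-1})$.

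**The subtraction cost of Step 1.** Fix two fibre names, possibly equal, with initial sizes $n_X,n_Y\ge\sigma$. Follow their block $X\times Y$ while both exist and are big. We show that its total subtraction cost is $O(\sigma)$ per defect plus $\tilde O(\sigma n_Xn_Y)$. Summing over all pairs of names then gives $\tilde O(n^2\sigma)$.

Cut the sequence of normal colourings into *stretches*, the maximal intervals in which the sets $X$ and $Y$ do not change. Within a stretch, the number $q_Y$ of colours in the block does not decrease.

*Claim. If a stretch ends with $X,Y$ shrinking to $X',Y'$, then at its end $q_Y\le|X\setminus X'|+|Y\setminus Y'|$.*

By symmetry, assume that there is some $x\in X\setminus X'$. Fix $y_0\in Y'$. Every old colour $h$ of the block contains a pair $(x,y)$. At most $|Y\setminus Y'|$ colours do so with $y\notin Y'$. If $y\in Y'$, then the new colour of $(x,y)$ has target $Y'$ and source inside $X\setminus X'$. So $h$ meets $(X\setminus X')\times\{y_0\}$, which at most $|X\setminus X'|$ colours do. This proves the claim.

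First consider the rounds that touch the block while $q_Y\le\sigma$. Each costs at most $|X|q_Yd_Y$. In the first case of Lemma 10(b), this is $O(\sigma D_Y)$. In the second case, $d_Y=1$ and the round ends a stretch. By the claim, all such rounds together cost at most $n_X(n_X+n_Y)\le2\sigma n_Xn_Y$.

Now consider the rounds that touch the block while $q_Y>\sigma$. Each costs at most $n_Xn_Y$, so it suffices to show that there are $\tilde O(\sigma)$ of them. By the claim, they start in at most $2\sigma+1$ stretches. In each stretch, group those that also end inside the stretch into consecutive triples. At most three rounds per stretch are left over.

No row of $X\cup Y$ is abandoned in a round of a triple, since that would split a fibre. Let $W^0,W^1,W^2$ be the spans at the starts of the three rounds, and let $W^3$ be the span after the third. Lemma 11 gives hypothesis (i) of Lemma 7. The second round touches the block, and each value $f(h)$ is attained on $h$, so that round splits a colour of the block. This gives hypothesis (ii). By Lemma 7 there are $\tilde O(\sigma)$ triples in total. ∎

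**Lemma 13.** *Steps 3 and 4 are performed $O(\sigma^3)$ times and take total time $\tilde O(\sigma^{3+\tau})$.*

*Proof.* **Step 3** costs $\tilde O(\sigma^\tau)$. By (T2), its first iteration splits a colour in $P\times P'$, where $P'$ is the panel of $Y$ or of $Z$. Charge the step to $(P,P')$.

Let $\mathfrak A$ be the algebra generated by the colours inside $(P\cup P')^2$ after that first iteration. This set of colours is closed under transposition. The algebra has dimension at most $n^2$, so it is spanned by products of at most $n^2$ generators. After $j$ further iterations, all products of at most $2^j$ generators lie in $W$. Hence $\mathfrak A\subseteq W$ at the end of the step.

The algebra of the next step charged to $(P,P')$ contains $\mathfrak A$, and it also contains a colour that was not in $W$. So these algebras increase strictly. They all live on fewer than $4\sigma$ points. By Fact 4, at most $8\sigma$ steps are charged to each of the $O(\sigma^2)$ pairs of panels.

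**Step 4** multiplies an $O(\sigma)\times n$ matrix by an $n\times O(\sigma)$ matrix, in time $\tilde O(\sigma^{\tau+1})$. When it is performed, Step 3 does not apply. So by (T1), $W_{SS}$ is an algebra, and it is closed under transposition. The step splits a colour in $S\times S$, so these algebras increase strictly. By Fact 4 there are at most $2n$ such steps. ∎

**Lemma 14.** *Step 5 is performed at most $\sigma$ times for each big fibre name. Its total time is $\tilde O(\sigma^{3+\tau})$.*

*Proof.* One step costs $\tilde O(|X|\sigma^\tau)$, and the initial sizes of the names sum to $\tilde O(\sigma^2)$. So it suffices to prove the first assertion.

When Step 5 is performed, Steps 1–4 do not apply. So the following hold:

- all triples with two big ends, or with two small ends, are closed;
- $cW_{\Omega S}\subseteq W$ for every light colour $c$ with a big source, and in particular $W_{XS}W_{SS}\subseteq W$.

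Let $\Lambda$ be the span of $W_{XS}W_{S\Omega}$ and the light colours with source $X$. These facts give
$$\Lambda\subseteq W_{X\Omega}\qquad\text{and}\qquad\Lambda\,W_{\Omega S}\subseteq W .$$

Choose colours $c\subseteq X\times Z$ and $g\subseteq Z\times Y$ with $cg\notin W$. Then $c$ is not light, so $Z$ is big. Hence $gg^T\in W$, and so $\mu:=cgg^T\in W_{X\Omega}$.

We claim that $\mu\notin\Lambda$. The matrix $G=g^Tg$ lies in the algebra $W_{YY}$. Its pseudoinverse $G^+$ is a polynomial in $G$, and $gGG^+=g$. If $\mu\in\Lambda$, then $\mu g\in W_{XY}$, and therefore
$$cg=(\mu g)G^+\in W_{XY}W_{YY}\subseteq W .$$
This is a contradiction, and the claim follows.

Now consider all $m$ executions of Step 5 for this name. Fix a vertex $x$ that lies in $X$ at the last of them. At the start of the $i$-th execution, let $V_i$ and $L_i$ be the spaces of $x$-th rows of $W_{X\Omega}$ and of $\Lambda$. By (N3), taking row $x$ is injective on $W_{X\Omega}$.

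We have $V_i\subseteq V_{i+1}$. We also have $L_i\subseteq L_{i+1}$, because parts of light colours are light and $S$ grows. Row $x$ of $\mu$ lies in $V_i\setminus L_i$. After the step we have $cg\in W$, so row $x$ of $\mu=(cg)g^T$ lies in $L_{i+1}$. Thus the natural map
$$V_i/L_i\longrightarrow V_{i+1}/L_{i+1}$$
has a nonzero kernel.

It remains to bound the cokernels. At time $i$, the colours partition row $x$ into classes, whose indicator vectors form a basis of $V_i$. Classes of size at most $\sigma$ lie in $L_i$. Arrange the larger classes in a forest: level $i$ consists of the large classes at time $i$, and parents are given by inclusion. The leaves are disjoint subsets of $\Omega$, so there are at most $\sigma$ of them.

The dimension of $V_1/L_1$ is at most the number of roots. The $i$-th cokernel is spanned by level $i+1$, with one child of each parent omitted. The number of roots, plus the number of children not omitted over all levels, equals the number of leaves. Therefore
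$$1\le\dim V_m/L_m\le\sigma-(m-1),$$
and $m\le\sigma$. ∎

## 7. Finding the next step

**Lemma 15.** *With total maintenance time $\tilde O(n^2\sigma)$, the next step, or the absence of one, can be found in time $\tilde O(n)$.*

*Proof.* For Step 1, keep a list of the fresh names. Discard those whose colours lie in $S\times S$, since they never become relevant. Then every name is examined $O(1)$ times.

**Steps 2 and 5.** Let $X$ be big, with representative $x$. Consider the following sets $\Gamma$:

- the set of all colours with source $X$;
- for each dyadic interval of colour names, the set of light colours with source $X$ and name in that interval.

For each nonempty such set, store the vectors $u^Ta_\Gamma$ and $F_\Gamma=e_x^Ta_\Gamma b$. For each $y\in S$, store $\gamma(y)=u^Thv/\operatorname{val}(h)$, where $h$ is the colour of $(x,y)$. For each dyadic interval $I$ of fibre names, let $S_I$ be the union of the small fibres with names in $I$, and store $bv_{S_I}$. Then
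$$T(\Gamma,I)=(u^Ta_\Gamma)(bv_{S_I})-\sum_{y\in S_I}F_\Gamma(y)\gamma(y)$$
can be evaluated in time $\tilde O(n)$.

We have $T(\Gamma,I)=u^T(a_\Gamma b-w)v_{S_I}$. Here $w$ is supported on the rows $X$, and on each colour $h$ it equals the average of $a_\Gamma b$ over row $x$ of $h$. So $T(\Gamma,I)=0$ exactly when $cW_{\Omega S_I}\subseteq W$ for all $c\in\Gamma$. This condition does not depend on $x$.

For each $X$ we also maintain two values of $T$, both with $S_I=S$: one for all colours and one for all light colours. Scanning these values finds $X$. Binary search then finds $c$ and $Y$.

The maintenance costs are as follows.

- A record change affects $\tilde O(1)$ entries of the vectors $u^Ta_\Gamma$ and $bv_{S_I}$.
- A change of one entry of $b$ affects $O(\log n)$ entries of the vectors $F_\Gamma$ for each big fibre. This is $\tilde O(\sigma)$ entries in all.
- A record change concerns at most two colours. A colour with a small target has fewer than $\sigma$ pairs in row $x$, so $O(\sigma)$ entries of $\gamma$ are affected.
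- A record change in row $x$ affects $\tilde O(n)$ entries of the vectors $F_\Gamma$. A row has $\tilde O(n)$ record changes. Including initialization, this costs $\tilde O(n^2)$ for each of the $\tilde O(\sigma)$ representatives.

The maintained values of $T$ are differences of inner products. They are updated with $O(\sigma)$ operations when an entry of $bv_S$ changes, and with $O(1)$ operations when any other entry changes. The total is $\tilde O(n^2\sigma)$.

**Steps 3 and 4.** We search for a nonzero $\theta(P,g)$, first with $Z$ small and then with $Z$ big. This search is made only when Step 2 does not apply, so all triples of type (small, small, big) are closed. By (T1) and (T2), for big $Z$ the condition $\theta(P,g)\ne0$ is then exactly the condition of Step 4. In particular, it does not depend on the representative.

For a colour $c$, let $\bar u(c)$ be the average of $u_x$ over all $x$ with $(x,z)\in c$, where $z$ is the representative of the target of $c$. Define the row vectors
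$$\varphi_P=\sum_{c\subseteq P\times\Omega}\bar u(c)\;u'^Tc,\qquad\psi_P=\sum_{h\subseteq P\times S}\frac{u'^Thv}{|h|}\;u^Th .$$
Expanding the two averages in the definition of $\theta$ gives
$$\theta(P,g)=\varphi_P\,(gv)-\big(|Z|\,e_z^Tg\big)\,\psi_P^T .$$

Store the sums of $\varphi_P$ and of $\psi_P$ over dyadic intervals of panel numbers. Store the sums of $\beta_g\,gv$ and of $\beta_g|Z|e_z^Tg$ over dyadic intervals of colour names. These last sums run over colours with a small target, and are kept separately for small and big sources.

For any two such intervals, $\sum_{P,g}\beta_g\theta(P,g)$ can now be evaluated in time $\tilde O(n)$. Different colours use different variables $\beta_g$, and different panels use disjoint sets of variables $u_x$. So the sum is nonzero exactly when one of its terms is. Binary search finds $g$ and then $P$.

The maintenance costs are as follows.

- With the coefficients held fixed, a record change affects $\tilde O(1)$ stored entries.
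- A record change alters at most two of the coefficients $u'^Thv/|h|$. Each multiplies a vector with fewer than $\sigma$ nonzero entries.
- When a fibre $Z$ changes as a set, we recompute its contributions $\beta_g|Z|e_z^Tg$ in time $\tilde O(n)$. Fewer than $2n$ sets are ever fibres.
- While $z$ remains the representative of $Z$, a coefficient $\bar u(c)$ with target $Z$ changes only if a record in column $z$ changes. This gives $\tilde O(n)$ coefficient changes, each costing $\tilde O(|Z|)$. Including initialization, a representative therefore costs $\tilde O(n|Z|)$.

Big fibres have $\tilde O(\sigma)$ representatives in total, and small fibres have $O(n)$. So the total is again $\tilde O(n^2\sigma)$. ∎

## 8. Proof of Theorem 1

Correctness was shown in Section 5.3. A request that splits no colour is recognized in time $\tilde O(|L|+1)$ and needs no further work. Every other request strictly enlarges the algebra $W$, so by Fact 4 there are at most $2n$ of them. Lemmas 8 and 10–15 allow arbitrary additional splits between steps, so they apply to the whole online run.

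By Lemmas 12–14, the algorithm performs $\tilde O(\sigma^3)$ steps, of total cost $\tilde O(\sigma^{3+\tau})$. By Lemma 15, finding them costs $\tilde O(n^2\sigma+\sigma^3n)=\tilde O(\sigma^5)$. Normalization and the stored sums cost $\tilde O(n^2)$.

The total is $\tilde O(n^{(3+\tau)/2})$. Take $\tau=\omega+\varepsilon$. For suitable constants, all the high-probability events hold together with probability at least $1-n^{-\kappa}$. We abort if the time bound is exceeded. ∎
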